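\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\g}{\mathfrak g}

\title{Round slices and Riemannian submanifolds of Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The Teichm\"uller--Kobayashi metric of $\T_{g,n}$ is a Finsler metric
that is Euclidean on every complex tangent line. Real arcs and
holomorphic curves in $\T_{g,n}$ are therefore Riemannian. We show that
no other $C^1$ submanifold is Riemannian. We also show that no tangent
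space of $\T_{g,n}$ contains a Euclidean subspace of real dimension
three. These results answer Questions 1, 2 and 3 of
Antonakoudis~\cite[\S8]{A1}.

The proofs complexify the unit sphere of a Euclidean subspace and follow
the periods of the dual quadratic differentials. A transcendence theorem
and a Cauchy--Schwarz inequality force these periods to have finite
monodromy. We then show that families of differentials with this
property are too small to carry the sphere.

\section{The setting}

We assume throughout that $3g-3+n\geq2$. We regard $X\in\T_{g,n}$ as a
compact Riemann surface with a set $P$ of $n$ marked points. The
cotangent space at $X$ is $Q=H^0(X,K_X^2(P))$, with the norm
$\|q\|_1=\int_X|q|$. The tangent space $T=T_X\T_{g,n}$ carries the dual
norm $\|\cdot\|$, which is the Kobayashi norm by Royden's
theorem~\cite{Royden}. A real linear subspace $V\subset T$ is
\textit{round} if the norm on $V$ comes from an inner product.

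Fix a level structure for which the moduli space $\M$ covered by
$\T_{g,n}$ is a smooth fine moduli space over $\Qb$. Let $Y_X\subset\M$
be the smallest closed subvariety defined over $\Qb$ that contains the
image of $X$. This image is a smooth point of $Y_X$, so $T_XY_X$ is a
complex subspace of $T$. Only countably many varieties occur as $Y_X$,
and $Y_X=\M$ for all $X$ outside a countable union of proper
subvarieties.

\section{Main results}

\subsection*{Round slices}
The first result concerns a single tangent space, at an arbitrary point.

\begin{thm}\label{thm:slices}
Every round subspace of $T_X\T_{g,n}$ has real dimension at most two.
In particular, there is no round complex two-dimensional slice.
\end{thm}

\begin{cor}\label{cor:bsd}
Let $\mathcal B$ be a bounded symmetric domain with
$\dim_\C\mathcal B\geq2$. No tangent space of $\mathcal B$, with its
Kobayashi norm, admits a real-linear isometric embedding in
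$T_X\T_{g,n}$. Thus no map $\mathcal B\to\T_{g,n}$, holomorphic or not,
has an isometric differential at even one point.
\end{cor}

\subsection*{Holomorphic rigidity}
The second result determines all Riemannian submanifolds.

\begin{thm}\label{thm:riem}
Let $M$ be a manifold of dimension at least two with a continuous
Riemannian metric. Let $f:M\to\T_{g,n}$ be a $C^1$ map such that $df$
preserves the norms of tangent vectors. Then $\dim M=2$ and $f$
parametrizes an immersed holomorphic curve.
\end{thm}

We write $\mathbb{CH}^1$ for the unit disk with its metric of curvature
$-4$.

\begin{cor}\label{cor:disk}
A $C^1$ map $f:\mathbb{CH}^1\to\T_{g,n}$ such that $df$ preserves norms
is holomorphic or anti-holomorphic, and its image is a Teichm\"uller
disk.
\end{cor}

Theorem~\ref{thm:riem} rests on the following statement about planes.

\begin{thm}\label{thm:planes}
Let $V\subset T_X\T_{g,n}$ be a round real plane. If $g=0$, or if
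$V\subset T_XY_X$, then $V$ is a complex line.
\end{thm}

So the round planes are exactly the complex lines at every point in genus
zero, and at a very general point in every genus. We do not know whether
the same holds at the remaining points; see \S\ref{sec:final}.

\subsection*{Remarks}~\\
\noindent 1. The closest earlier results are due to Antonakoudis. He
proved that \textit{totally geodesic} isometries
$\mathbb{CH}^1\to\T_{g,n}$ are holomorphic or
anti-holomorphic~\cite{A1,A2}. He also excluded \textit{holomorphic}
isometric immersions into $\T_{g,n}$ of bounded symmetric domains, and of
complete K\"ahler manifolds with holomorphic curvature at least $-4$, in
complex dimension two or more~\cite{A1,A3}. Theorem~\ref{thm:riem} makes
no assumption on geodesics, complex structure, completeness or curvature,
and Theorem~\ref{thm:slices} is pointwise. The absence of round complex
planes in the \textit{cotangent} space is \cite[Theorem~8.1]{A1}. By
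duality, Theorem~\ref{thm:slices} concerns quotients of $Q$ rather than
subspaces.

\medskip\noindent 2. Later rigidity theorems of Wright~\cite{Wright},
Benirschke and Serv\'an~\cite{BS}, and Jia~\cite{Jia} concern totally
geodesic complex submanifolds. Our submanifolds need be neither totally
geodesic nor complex.

\medskip\noindent 3. Several ideas are borrowed. Complexifying a real
isometry is the method of~\cite{A2}. The map $\pi_q$ below, and its
comparison with the Hodge norm, are studied by Kahn and Wright~\cite{KW}.
Our tame forms are modelled on the norm of Avila, Gou\"ezel and
Yoccoz~\cite{AGY}. The Ax--Schanuel theorem has been applied to strata of
differentials in~\cite{BT,BU}. The use of holomorphic $2$-forms in
\S\ref{sec:flat} was suggested by Pirola's rigidity theorem for
hyperelliptic curves in abelian varieties~\cite{Pirola}.

\section{Preliminaries on norms and periods}

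\subsection*{Duality}
Let $v\in T$ be a unit vector. By Hahn--Banach, it is represented by a
Beltrami differential $\mu$ with $\|\mu\|_\infty=1$. If $\|q\|_1=1$ and
$v(q)=1$, then $\mu=\bar q/|q|$. Hence there is exactly one such $q$,
denoted $q_v$, and $v\mapsto q_v$ is a homeomorphism between the unit
spheres of $T$ and $Q$. In particular, the norm on $T$ is strictly
convex. Also, $q_v$ and $q_w$ are proportional over $\C$ if and only if
$v$ and $w$ are.

\subsection*{Double covers}
For $q\in Q\setminus0$, let $D_q$ be the union of $P$ and the zeros of
$q$. Let $\Sigma_q\to X$ be the canonical double cover, possibly
disconnected, on which $q=\omega_q^2$ for a holomorphic $1$-form
$\omega_q$. Let $Z_q$ be the preimage of $D_q$, and let
\[H_q=H^1(\Sigma_q,Z_q;\C)^-\]
be the part of the relative cohomology that is odd under the deck
involution. It carries a mixed Hodge structure with Deligne splitting
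\[H_q=F_q\oplus\overline{F_q}\oplus W_q,\]
of types $(1,0)$, $(0,1)$ and $(0,0)$. Here $F_q$ is the space of odd
holomorphic $1$-forms and $W_q$ is the kernel of the map to absolute
cohomology. We write $\omega_q$ for both the form and its class. For
$\eta\in F_q$, put $\|\eta\|_2^2=\frac i2\int_X\eta\wedge\bar\eta$, so
that $\|\omega_q\|_2^2=\|q\|_1$.

A closed odd measurable $1$-form $\theta$ on $\Sigma_q$ is
\textit{$C$-tame} if $|\theta|\leq C|\omega_q|$ almost everywhere. Such a
form has Lipschitz local primitives, so it defines a class in $H_q$.
Every class has a tame representative, for instance one that vanishes
near $Z_q$. Define $\pi_q:H_q\to T$ by
\begin{equation}\label{eq:pi}
\pi_q[\theta](\phi)=\frac i2\int_X\frac{\phi}{\omega_q}\wedge\theta,
\qquad\phi\in Q.
\end{equation}
This depends only on $[\theta]$. Indeed, if $\theta=df$ with $f=0$ on
$Z_q$, the boundary terms in Stokes' formula on circles of radius $r$
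about $D_q$ are $O(r^2|\phi|)=O(r)$. Thus \eqref{eq:pi} is the Poincar\'e
pairing of $[\theta]$ with the class of $\phi/\omega_q$ in
$H^1(\Sigma_q\setminus Z_q)^-$. Note that
$\pi_q(\bar\omega_q)=[\bar q/|q|]$.

We call a family of differentials \textit{equisingular} if the
multiplicities of the zeros, and the order at each marked point, are
constant. In such a family the spaces $H_q$ form a local system.

\begin{lem}\label{lem:pi}
\textup{(a)} The kernel of $\pi_q$ is contained in $F_q$.

\textup{(b)} Along an equisingular path $(X_s,q_s)$, the map $\pi_{q_s}$
sends the derivative of the class $\omega_{q_s}$ to the velocity of
$X_s$.
\end{lem}

\begin{proof}
(a) Let $\eta$ be an odd meromorphic form with at most simple poles, all
on $Z_q$. Being odd, it has no pole at a ramification point, and it
follows that $\omega_q\eta\in Q$. A class in $\ker\pi_q$ therefore
annihilates all such forms. Their annihilator is $F_q$.

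(b) Choose diffeomorphisms $f_s:X_0\to X_s$ preserving the marked points,
with $f_0=\mathrm{id}$ and $f_s^*q_s=q_0$ near $D_{q_0}$. The derivative
of $f_s^*\omega_{q_s}$ at $s=0$ vanishes near $Z_{q_0}$. Its $(0,1)$-part
is $\mu\omega_{q_0}$, where $\mu$ represents the velocity. Now apply
\eqref{eq:pi}.
\end{proof}

The next lemma plays a central role. It shows that the identity
$\pi_q(\bar\omega_q)=[\bar q/|q|]$ cannot be imitated by twisting the
cohomology.

\begin{lem}\label{lem:cs}
Let $q,q'\in Q\setminus0$. Let $\kappa:H_{q'}\to H_q$ be a real
isomorphism that takes $W_{q'}$ to $W_q$ and preserves the intersection
forms on the quotients. Suppose that
\[\pi_q(\kappa\bar\omega_{q'})=\pi_{q'}(\kappa^{-1}\bar\omega_q)=v,
\qquad\|v\|=1,\qquad v(q)=1.\]
Then $q=q'=q_v$ and $\kappa\bar\omega_{q'}=\bar\omega_q$.
\end{lem}

\begin{proof}
Write $\kappa\bar\omega_{q'}\equiv\alpha+\bar\eta$ modulo $W_q$, with
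$\alpha,\eta\in F_q$. Since $\kappa$ preserves the intersection form,
$\|\eta\|_2^2-\|\alpha\|_2^2=\|\omega_{q'}\|_2^2$. Evaluating $v$ on
$\omega_q\eta\in Q$ gives
\[\|\eta\|_2^2=v(\omega_q\eta)\leq\|\omega_q\eta\|_1
\leq\|\omega_q\|_2\|\eta\|_2.\]
Hence $\|\omega_{q'}\|_2\leq\|\eta\|_2\leq\|\omega_q\|_2$. By symmetry,
equality holds throughout. So $\alpha=0$ and $|\eta|=|\omega_q|$
pointwise, which gives $\eta=c\,\omega_q$ with $|c|=1$. From
$1=v(q)=\bar c\|q\|_1$ we get $c=1$ and $q=q_v$.

The class $\kappa\bar\omega_{q'}-\bar\omega_q$ now lies in
$W_q\cap\ker\pi_q$, which is zero by Lemma~\ref{lem:pi}(a). Therefore
$v=\pi_{q'}(\bar\omega_{q'})$, and $q'=q_v$ as well.
\end{proof}

\subsection*{Hodge theory}
Let $\mathbb V$ be an admissible, graded-polarizable, integral variation
of mixed Hodge structure on a smooth irreducible variety $S$. The spaces
$H_q$ in an algebraic equisingular family form such a variation. Let $G$
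be the identity component of the Zariski closure of the monodromy group,
and let $\g$ be its Lie algebra. We use three known results.

\begin{enumerate}[label=(H\arabic*),leftmargin=*]
\item \textit{The fixed part}~\cite{SZ,Andre}. The global flat sections
of $\mathbb V$ carry a mixed Hodge structure for which evaluation at
every point is a morphism.

\item \textit{Monodromy}~\cite{Deligne,Andre}. The image of $G$ acting
on $\mathrm{Gr}^W\mathbb V$ is semisimple. At a very general $x\in S$,
the Mumford--Tate group normalizes $G$, so $\g$ is a mixed Hodge
substructure of $\mathrm{End}(\mathbb V_x)$.

\item \textit{Ax--Schanuel} (\cite[Theorem~1.3]{BT}; see
also~\cite[Theorem~A]{BCFN}). Fix $x_0\in S$. In the algebraic bundle of
isomorphisms $\mathbb V_x\to\mathbb V_{x_0}$, let $\Omega$ be the Zariski
closure of the set of parallel transport maps. Near the identity of
$\mathbb V_{x_0}$, the flat trivialization identifies $\Omega$ with
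$S\times G$. If an irreducible analytic germ $C\subset S$ at $x_0$ is
Zariski dense in $S$, then the Zariski closure of $C\times\{1\}$ in
$\Omega$ has dimension at least $\dim C+\dim G$.
\end{enumerate}

\section{Complexifying a round sphere}\label{sec:complex}

A \textit{flat family} on $X$ consists of a smooth irreducible variety
$B$, an equisingular regular map $q:B\to Q\setminus0$, and a vector space
$U$ of global flat sections of $H_q$, such that
\[\omega_q\in U\subset F_q\quad\text{at every point of }B.\]
The norm $\|\cdot\|_2$ on $U$, and on $\overline U$, is given by the
intersection form, so it does not depend on the point of $B$.

If $V$ is a round plane with orthonormal basis $e_1,e_2$, we put
$a_\pm=(e_1\mp ie_2)/2$. The unit circle of $V$ is then
$\{\lambda a_++\lambda^{-1}a_-:|\lambda|=1\}$. The plane is a complex
line if and only if $a_+=0$ or $a_-=0$.

The goal of this section is the following.

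\begin{thm}\label{thm:structure}
Let $V\subset T$ be round, of real dimension $k\geq2$. There is a flat
family $(B,q,U)$ with $\dim B=k-1$ and the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item The closure of the image of $B$ in $\PP Q$ contains $[q_v]$ for
every unit vector $v\in V$.
\item If $k=2$, there are a nonconstant regular function
$\lambda:B\to\C^*$ and a regular map $\tilde\omega:B\to\overline U$ with
\[\pi_q(\tilde\omega)=\lambda a_++\lambda^{-1}a_-.\]
Put $\rho=\|\tilde\omega\|_2/\|\omega_q\|_2$. For every $x\in B$ there is
$x^*\in B$ with $|\lambda(x)\lambda(x^*)|=1$ and $\rho(x)\rho(x^*)=1$.
\end{enumerate}
\end{thm}

\subsection*{Outline of the proof}
We treat $q$ and $\bar q$ as independent variables. Roundness becomes an
algebraic relation among their periods. By Ax--Schanuel, the relation
survives twisting by any small element of the monodromy group. By
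Lemma~\ref{lem:cs}, real twists have no effect. Hodge theory then shows
that the monodromy of $\omega_q$ is finite.

\subsection*{Proof of Theorem~\ref{thm:structure}}~\\
\noindent\textbf{Step 1.} \textit{The Zariski closure.}
Let $Q\times\overline Q$ be the space of pairs $(q,q')$, with the
conjugate complex structure on the second factor. The map
$\tau(q,q')=(q',q)$ is an anti-holomorphic involution, and we call its
fixed points \textit{real}. For $v$ in the unit sphere $\mathsf S$ of
$V$, put $x(v)=(q_v,q_v)$.

Choose a nonempty open set $O\subset\mathsf S$ for which the Zariski
closure of $x(O)$ is minimal. Every nonempty open subset of $O$ has the
same closure. This closure is $\tau$-invariant. It is also irreducible,
because one member of a finite closed cover of $O$ has interior. Let $S$
be a smooth, $\tau$-invariant, dense Zariski open subset of it on which
$q$ and $q'$ are nonzero and equisingular. Fix $v_0\in O$ with
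$x_0=x(v_0)\in S$.

The spaces $H_q\oplus H_{q'}$ form an admissible variation on $S$. The
second summand is the cohomology of the conjugate curve
$\overline{\Sigma_{q'}}$, so its part of type $(1,0)$ is
$\overline{F_{q'}}$. Let $G$, $\g$ and $\Omega$ be as in (H2) and (H3).
We write elements of $G$ and $\g$ as pairs $(g_1,g_2)$ and
$(\xi_1,\xi_2)$.

Since $H_q=H_{q'}$ at $x_0$, a point $(\varphi_1,\varphi_2)\in\Omega$
determines an isomorphism $\kappa=\varphi_1^{-1}\varphi_2:H_{q'}\to H_q$.
In the flat trivialization, $\kappa=g_1^{-1}g_2$. Define
\[
\Psi=\Bigl(\pi_q(\kappa\bar\omega_{q'}),\
\overline{\pi_{q'}\bigl(\overline{\kappa^{-1}\omega_q}\bigr)}\Bigr)
\in T\oplus\overline T,
\qquad N=\pi_q(\kappa\bar\omega_{q'})(q)\in\C.
\]
These are regular maps on $\Omega$, since $\omega_q$, $\phi/\omega_q$ and
their counterparts on $\overline{\Sigma_{q'}}$ are algebraic de Rham
classes. Let $\Psi_1,N_1$ be their restrictions to $S\times\{1\}$. At a
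real point near $x_0$ we have $\Psi_1=(v,\bar v)$ with $v=[\bar q/|q|]$,
and $N_1=\|q\|_1$.

\medskip\noindent\textbf{Step 2.}
\textit{The map $(\Psi_1,N_1)$ is an immersion at $x_0$.}
It respects the real structures, so it suffices to test real tangent
vectors. Let $(q_s,q_s)$ be a smooth path of real points starting at
$x_0$, with velocity $\dot q$, and let $v_s=[\bar q_s/|q_s|]$. Then
\[\mathrm{Re}\,(v_s-v_0)(q_s-q_0)
=\int_X(|q_s|+|q_0|)\bigl(1-\cos\arg(q_s/q_0)\bigr).\]
Divide by $s^2$ and apply Fatou's lemma to obtain
\[\mathrm{Re}\,\dot v(\dot q)\geq
\int_X|q_0|\,\bigl(\mathrm{Im}(\dot q/q_0)\bigr)^2.\]
If $\dot v=0$, then $\dot q$ is a real multiple of $q_0$. If also
$\dot N_1=0$, then $\dot q=0$.

\medskip\noindent\textbf{Step 3.} \textit{Ax--Schanuel.}
Embed $V\otimes\C$ in $T\oplus\overline T$ by extending
$v\mapsto(v,\bar v)$. Let $\mathsf S_\C\subset V\otimes\C$ be the affine
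quadric whose real points are $\mathsf S$. It is smooth and irreducible,
of dimension $k-1$.

By Step 2, the local image of $(\Psi_1,N_1)$ is a complex submanifold. It
contains an open piece of $\mathsf S\times\{1\}$, hence one of
$\mathsf S_\C\times\{1\}$. The preimage of this piece is a smooth germ
$C\subset S$ of dimension $k-1$. It contains $x(v)$ for $v$ near $v_0$,
so it is Zariski dense in $S$.

Let $R\subset\Omega$ be the Zariski closure of $C\times\{1\}$. It is
irreducible, and $\dim R\geq k-1+\dim G$ by (H3). On $R$ we have
$\Psi\in\mathsf S_\C$ and $N=1$. Near $(x_0,1)$, the map
\[(x,g)\mapsto(\Psi(x,g),N(x,g),g)\]
is an embedding that takes $R$ into $\mathsf S_\C\times\{1\}\times G$.
Comparing dimensions, $R$ is locally a graph $x=x(\sigma,g)$ over
$\mathsf S_\C\times G$.

For $\sigma=(v,\bar v)$ with $v\in\mathsf S$, and for $g\in G(\R)$,
Lemma~\ref{lem:cs} applies to the point $x(\sigma,g)$. It gives
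\begin{equation}\label{eq:twist}
x(\sigma,g)=x(v),\qquad g_1\omega_{q_v}=g_2\omega_{q_v},
\end{equation}
for all such $(v,g)$ near $(v_0,1)$. These real points form a set of
uniqueness, so $x(\sigma,g)$ does not depend on $g$. Thus $R=C\times G$
locally. As $R$ is irreducible and dominates $S$, we conclude that
$\dim S=k-1$. In particular, the points $x(v)$ fill a neighborhood of
$x_0$ in the real locus of $S$.

\medskip\noindent\textbf{Step 4.} \textit{Finite monodromy.}
Use the flat trivialization near $x_0$ to identify all $H_q$ and $H_{q'}$
with one space $H$, and all $W_q$ and $W_{q'}$ with $W\subset H$. Let
$U\subset H$ be the span of the classes $\omega_{q_v}$ for $v$ near
$v_0$. By the identity theorem, $\omega_q\in U$ and
$\bar\omega_{q'}\in\overline U$ near $x_0$, and after any analytic
continuation. So $U$ is invariant under monodromy. By \eqref{eq:twist},
$\xi_1=\xi_2$ on $U$ for all $\xi\in\g$. We claim that $\g$ annihilates
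$U$.

We work at a real point $x(v)$ that is very general in the sense of (H2).
Such points are dense in the real locus near $x_0$. Write $F=F_{q_v}$.

First consider absolute cohomology. Let $E\subset H/W$ be the subspace on
which $g_1=g_2$ for all $g\in G$. It is rational and $G$-invariant, and it
contains the image of $U$. Let $\mathfrak s$ be the image of $\g$ acting
on $H/W\oplus H/W$. By (H2) it is a semisimple Lie algebra and a Hodge
substructure.

If $\xi\in\mathfrak s^{-1,1}$, then $\xi_1$ takes values in $\overline F$
and $\xi_2$ takes values in $F$. So $\xi$ annihilates $E$, and the same
holds for $\mathfrak s^{1,-1}$. The ideal of $\mathfrak s$ complementary
to the annihilator of $E$ is preserved by the Hodge circle, as every
ideal is. It therefore has type $(0,0)$, and its real points preserve the
Hodge inner product. Thus a finite index subgroup of the monodromy group
preserves both an inner product and a lattice in $E$. The monodromy on
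$E$ is then finite, so $\g$ annihilates $E$. In particular,
\begin{equation}\label{eq:abs}
\xi_1U\subset W\quad\text{for all }\xi\in\g.
\end{equation}

The monodromy on $W$ is finite, so $\g$ annihilates $W$. Hence the kernel
of $\g\to\mathfrak s$ is $\g^{-1,0}\oplus\g^{0,-1}$. If
$\xi\in\g^{0,-1}$, then $\xi_1F=0$. If $\xi\in\g^{-1,0}$, then
$\xi_2F=0$. In both cases $\xi_1\omega_{q_v}=\xi_2\omega_{q_v}=0$. This
holds for a dense set of $v$, so the action of $\g$ on $U$ factors
through $\mathfrak s$. By \eqref{eq:abs}, commutators act trivially on
$U$. Since $\mathfrak s=[\mathfrak s,\mathfrak s]$, the claim follows.

\medskip\noindent\textbf{Step 5.} \textit{The flat family.}
Let $B\to S$ be a connected finite \'etale cover whose monodromy lies in
$G$. On $B$, the spaces $U$ and $\overline U$ consist of global flat
sections of $H_q$, and also of $H_{q'}$. Each generator $\omega_{q_v}$ of
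$U$ lies in $F_q$ at one point, hence at all points by (H1). So $(B,q,U)$
is a flat family.

Continue $\kappa$ along paths by parallel transport. It is then real, and
it preserves the weight filtrations and intersection forms. The class
$\tilde\omega=\kappa\bar\omega_{q'}\in\overline U$ and the map $\Psi_1$
are single-valued on $B$. They are regular, because global flat sections
are algebraic. Moreover $N_1=1$, and $\Psi_1:B\to\mathsf S_\C$ is
dominant. So the image of $\Psi_1$ contains $(v,\bar v)$ for a dense set
of $v\in\mathsf S$. At any preimage, $q=q_v$ by Lemma~\ref{lem:cs}. This
proves (i), by continuity.

If $k=2$, then $\mathsf S_\C\cong\C^*$, and $\lambda$ is defined by
\[\Psi_1=(\lambda a_++\lambda^{-1}a_-,\
\lambda^{-1}\bar a_++\lambda\bar a_-).\]
Since $\kappa$ preserves the intersection form,
$\rho^2=\|q'\|_1/\|q\|_1$. Given $x\in B$, join it to the base point by a
path, project the path to $S$, apply $\tau$, and lift again. Let $x^*$ be
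the new endpoint. This operation exchanges $q$ with $q'$ and $\kappa$
with $\kappa^{-1}$. It therefore replaces $\lambda$ by $1/\bar\lambda$
and $\rho$ by $1/\rho$, which proves (ii).\qed

\section{Flat families and round slices}\label{sec:flat}

Here we bound the size of a flat family and deduce
Theorem~\ref{thm:slices}.

\begin{thm}\label{thm:flat}
The image of a flat family in $\PP Q$ has dimension at most one. If
$g=0$, it is a point.
\end{thm}

\subsection*{Outline of the proof}
The elements of $U$ extend to holomorphic $1$-forms on the total space of
the double covers. Their wedge products descend to $X\times B$ and vanish
along the zero divisor of $q$. When $B$ is a surface, this divisor is too
positive for that to happen unless the products are zero.

\subsection*{One-forms on the total space}
Let $(B,q,U)$ be a flat family. After passing to a finite cover, we may
assume that the points of $Z_q$ are given by sections $\zeta_j$ of the
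family $\mathcal S\to B$ of curves $\Sigma_q$. Since $Z_q$ is nonempty,
each component of $\mathcal S$ has connected fibers. Let
$\overline{\mathcal S}$ be a smooth projective compactification.

\begin{lem}\label{lem:forms}
For each $u\in U$ there is a unique holomorphic $1$-form $\eta_u$ on
$\overline{\mathcal S}$ that restricts to $u$ on every fiber and
satisfies $\zeta_j^*\eta_u=0$ for all $j$. It is odd under the deck
involution.
\end{lem}

\begin{proof}
We treat each component separately. By Deligne's global invariant cycle
theorem~\cite{Deligne}, the absolute class of $u$ is the restriction of a
holomorphic $1$-form $\eta$ on $\overline{\mathcal S}$. Since $u\in F_q$,
the restriction of $\eta$ to each fiber is the form $u$. As $\eta$ is
closed and the relative periods of $u$ are constant,
\[\zeta_j^*\eta-\zeta_i^*\eta=d\int_{\zeta_i}^{\zeta_j}\eta=0.\]
The common form $\zeta_j^*\eta$ extends holomorphically to any smooth
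projective model of $B$. Subtracting its pullback from $\eta$ gives
$\eta_u$. A closed form that vanishes on the fibers and on a section is
zero. This proves uniqueness, and hence oddness.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:flat}}
Suppose that the theorem fails. After restricting to a subvariety, we may
assume that $B\to\PP Q$ is generically finite, and that either
$\dim B=2$, or $\dim B=1$ and $g=0$. Choose a smooth projective
compactification $\overline B$ on which $[q]$ is a morphism. Let $L$ be
the pullback of $\mathcal O(1)$.

\medskip\noindent\textbf{Step 1.}
\textit{All products $\eta_u\wedge\eta_{u'}$ vanish.}
Such a product is invariant under the deck involution. Holomorphic forms
are birational invariants and have holomorphic traces, so it descends to
a holomorphic $2$-form $\Theta$ on $X\times\overline B$. If $g=0$ and
$\dim B=1$, every such form is zero.

Let $\dim B=2$. View $q$ as a section of $K_X^2(P)\boxtimes L$, with zero
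divisor $\mathcal D$. This divisor is finite over $\overline B$, and each
of its components is the closure of the image of a section $\zeta_j$. So
$\Theta$ pulls back to zero on every component. The class of $\mathcal D$
is represented by $\theta_X+\theta_B$. Here $\theta_X$ is a positive form
on $X$, which exists since $4g-4+n>0$, and $\theta_B$ is the pullback of
the Fubini--Study form. Hence
\[0=\int_{\mathcal D}\Theta\wedge\overline\Theta
=\int_{X\times\overline B}\Theta\wedge\overline\Theta
\wedge(\theta_X+\theta_B).\]
The form $\theta_X+\theta_B$ is semipositive everywhere and positive on a
dense open set. Therefore $\Theta=0$.

\medskip\noindent\textbf{Step 2.}
\textit{The point $[\omega_q]\in\PP U$ is constant.}
We may assume $\dim U\geq2$. Apply the Castelnuovo--de Franchis
theorem~\cite{Catanese} to a component of $\overline{\mathcal S}$. It
gives a holomorphic map $h$ onto a curve of genus at least two, with
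$\eta_u=h^*\alpha_u$ for holomorphic $1$-forms $\alpha_u$ on that curve.
Since $\zeta_j^*\eta_u=0$, the map $h$ contracts each section $\zeta_j$
in that component to a point.

On each fiber $h$ is nonconstant, hence surjective, because
$\omega_q\neq0$. Let $u=\omega_q\in U$. Every zero of $\alpha_u$ is then
the image of a zero of $\omega_q$, and so lies in the fixed finite set
$\{h(\zeta_j)\}$. There are only finitely many possible divisors for
$\alpha_u$, so $[\omega_q]$ is constant.

\medskip\noindent\textbf{Step 3.} \textit{The point $[q]$ is constant.}
Let $\dot q$ be the derivative of $q$ in some direction on $B$. By
equisingularity, $\dot q/q$ has at most simple poles, located at zeros of
$q$ outside $P$. So $\dot q/(2\omega_q)$ is square integrable, hence
holomorphic on $\Sigma_q$. Its absolute class is the derivative of the
class of $\omega_q$, which is a multiple of $\omega_q$ by Step 2. Thus
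$\dot q$ is a multiple of $q$. This contradicts the generic finiteness of
$B\to\PP Q$.\qed

\subsection*{Proof of Theorem~\ref{thm:slices}}
Suppose that $V$ is round and $\dim_\R V=3$. Let $(B,q,U)$ be the family
from Theorem~\ref{thm:structure}. By Theorem~\ref{thm:flat}, the closure
of its image is an irreducible projective curve $\mathcal C\subset\PP Q$,
and $\mathcal C$ contains $[q_v]$ for every unit vector $v\in V$.

Assume first that $V\cap iV=0$. Then $v\mapsto[q_v]$ induces a continuous
injection $\R\PP^2\to\mathcal C$. After removing finitely many points of
$\R\PP^2$, invariance of domain makes this an open embedding in the
smooth locus of $\mathcal C$. That is impossible, because the smooth
locus is orientable.

Otherwise $V=\C e_1\oplus\R e_2$, with $e_1,e_2$ unit vectors and $e_2$
orthogonal to $\C e_1$. Every vector of $V'=\C e_1\oplus\C e_2$ is a
unimodular multiple of a vector of $V$. So
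$\|z_1e_1+z_2e_2\|^2=|z_1|^2+|z_2|^2$, and $v\mapsto[q_v]$ defines a
continuous injection $\PP V'\to\mathcal C$. Its image is compact, and is
open apart from finitely many points. As $\mathcal C$ is irreducible, the
image is all of $\mathcal C$.

The restriction of $q_v$ to $V'$ is the Hermitian dual of $v$. Hence the
linear projection $\mathcal C\to\PP(V'^*)$ is defined everywhere and is
bijective. So $\mathcal C$ has degree one. Write $\mathcal C=\PP Q_0$;
then restriction $Q_0\to V'^*$ is an isometry.

Choose an orthonormal basis $q_0,q_1$ of $Q_0$ with $[q_0]$ a general
point of $\mathcal C$. Lift $t\mapsto[q_0+tq_1]$ locally to $B$ and
rescale $\omega_q$. We obtain a holomorphic germ $u(t)=\sum u_jt^j$ with
values in the Hilbert space $U$ such that
\[\|u(t)\|_2^2=\|q_0+tq_1\|_1=\sqrt{1+|t|^2}.\]
The coefficients of $t^2\bar t^{\,2}$ give $\|u_2\|_2^2=-1/8$, a
contradiction.\qed

\subsection*{Proof of Corollary~\ref{cor:bsd}}
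If $\mathcal B$ has rank one, it is a ball, and its tangent spaces are
round of real dimension at least four. If it has higher rank, its tangent
spaces contain $\C^2$ with the supremum norm, by the polydisk theorem.
The first case is excluded by Theorem~\ref{thm:slices}, and the second by
the strict convexity of the norm on $T$.\qed

\section{Holomorphic rigidity}\label{sec:rigid}

We now prove Theorem~\ref{thm:planes} and derive
Theorem~\ref{thm:riem}. The main point is the following estimate.

\begin{prop}\label{prop:growth}
Let $V\subset T_XY_X$ be a round plane that is not a complex line. Let
$B$, $\lambda$ and $\rho$ be as in Theorem~\ref{thm:structure}, and let
$\overline B$ be the smooth compactification of the curve $B$. Then
$\rho\to\infty$ at every zero and every pole of $\lambda$ on
$\overline B$.
\end{prop}

\subsection*{Outline of the proof}
Because $V$ is tangent to $Y_X$, the whole flat family deforms in the
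directions $a_\pm$. This lets us write $\tilde\omega$ as a combination of
monodromy translates of $\omega_q$. These translates have uniformly tame
representatives. So $\pi_q(\tilde\omega)$ can be large only if
$\tilde\omega$ is large, even when zeros of $q$ collide.

\subsection*{Colliding zeros}
We first record the limit argument.

\begin{lem}\label{lem:limit}
Let $q_t\in Q\setminus0$ depend holomorphically on $t$ near $0$. Assume
that the family is equisingular for $t\neq0$, with $D_{q_t}=\{z_j(t)\}$
and each $z_j$ holomorphic at $0$. For small real $t>0$, let
$\beta_t\in H_{q_t}$ have a $C$-tame representative $\theta_t$, with $C$
independent of $t$. If $\beta_t\to0$ in the flat trivialization along the
positive axis, then $\pi_{q_t}(\beta_t)\to0$.
\end{lem}

\begin{proof}
Over compact subsets of $X\setminus D_{q_0}$, identify $\Sigma_{q_t}$
with $\Sigma_{q_0}$. Every sequence $t\to0$ has a subsequence along which
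the local primitives of $\theta_t$ converge locally uniformly. Then
$\theta_t$ converges weakly to a $C$-tame form $\theta_0$ on
$\Sigma_{q_0}$. The integrands in \eqref{eq:pi} are bounded by $C|\phi|$,
so $\pi_{q_t}(\beta_t)\to\pi_{q_0}[\theta_0]$. It remains to show that
$[\theta_0]=0$.

The group $H_1(\Sigma_{q_0},Z_{q_0})$ is generated by arcs $\gamma$ that
meet $Z_{q_0}$ only at their endpoints. We may assume that their ends are
radial segments in local coordinates on $X$. We may also choose the
directions of these segments to avoid the finitely many limiting
directions of the nonzero differences $z_i(t)-z_j(t)$.

Fix a small $\epsilon>0$. Replace each end of $\gamma$, within distance
$\epsilon$ of its endpoint $z_j(0)$, by the straight segment to $z_j(t)$.
For small $t$ these segments miss the other points of $D_{q_t}$. We
obtain relative cycles $\gamma_t$ whose class is flat in $t$, so
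$\int_{\gamma_t}\theta_t\to0$. Near $z_j(0)$ we have, uniformly in $t$,
\[|\omega_{q_t}|=O\bigl(|z-z_j(0)|^{-1/2}|dz|\bigr).\]
The ends therefore contribute $O(\epsilon^{1/2})$, both to
$\int_{\gamma_t}\theta_t$ and to $\int_\gamma\theta_0$. Hence
$\int_\gamma\theta_0=O(\epsilon^{1/2})$ for all small $\epsilon$, and
this period vanishes.
\end{proof}

\subsection*{Proof of Proposition~\ref{prop:growth}}
We may replace $B$ by a finite cover, so that Lemma~\ref{lem:forms}
applies. We treat a zero $p\in\overline B$ of $\lambda$. For a pole,
replace $\lambda$ by $\lambda^{-1}$ and exchange $a_+$ with $a_-$.

Choose a point $x_1\in B$ and a rational function $t$ that is a local
parameter at $p$. Let $\eta_1,\dots,\eta_r$ be the forms attached to a
basis of $U$. On the fibers, $\omega_q=\sum u_i\eta_i$ for regular
functions $u_i$ on $B$.

\medskip\noindent\textbf{Step 1.} \textit{Spreading out.}
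The marked curve $X$ with its level structure, and the data
\[\overline B,\ B,\ p,\ x_1,\ t,\ q,\ \overline{\mathcal S},\
\zeta_j,\ \eta_i,\ u_i,\]
are defined over a finitely generated extension of $\Qb$. They therefore
form the fiber at a point $y_0$ of a family of such data over a smooth
irreducible $\Qb$-variety $Y$. Here $y_0$ lies in no proper subvariety
defined over $\Qb$. After shrinking $Y$, we have the following.

\begin{enumerate}[label=(\alph*),leftmargin=*]
\item The curves $B_y$ form a topological fiber bundle over $Y$, with
section $x_1(y)$. Its total space carries an equisingular family of
differentials $q$ on the surfaces $X_y$.

\item The identity $\omega_q=\sum u_i\eta_i$ holds throughout. The
classes of the $\eta_i$ are flat along each $B_y$, because the $\eta_i$
are closed and vanish on the sections $\zeta_j$.

\item The function $t$ is a local parameter at $p(y)$. For a fixed
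integer $m$, the differential $t^{-m}q$ is holomorphic and nonzero at
$t=0$. The points $z_j(y,t)$ of $D_q$ are holomorphic at $t=0$, and the
order of contact of $z_i$ and $z_j$ there does not depend on $y$.

\item The classifying map $Y\to Y_X$ is a submersion at $y_0$.
\end{enumerate}
By (d), the vectors $a_\pm\in T_XY_X$ lift to vectors
$w_\pm\in T_{y_0}Y$.

\medskip\noindent\textbf{Step 2.}
\textit{The variation of $F_q$ lies in the span of the monodromy.}
Restrict $H_q$ to the section $x_1$. This is an admissible variation on
$Y$, with fiber $H=F\oplus\overline F\oplus W$ at $y_0$. Let $\Gamma$ be
its monodromy group and $G_Y$ the identity component of the Zariski
closure of $\Gamma$. In a flat trivialization, the Hodge filtration at
$y$ is the graph of a linear map $\xi(y):F\to\overline F\oplus W$. Extend
$\xi(y)$ by zero on $\overline F\oplus W$, and let $\xi_\pm$ be its
derivatives in the directions $w_\pm$.

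We claim that $\xi_\pm\in\mathrm{Lie}\,G_Y$. By (H2), $G_Y$ has no
nontrivial character. By Chevalley's theorem it is therefore the
stabilizer of its invariant tensors. Apply (H1) on a finite cover of $Y$.
It shows that the invariant tensors are spanned by tensors $\vartheta$ of
a single type $(j,j')$ at $y_0$, which remain in $F^j$ at nearby points.
Differentiating gives $\xi_\pm\vartheta\in F^j$. But $\xi_\pm$ lowers the
first index of the type by one, so $\xi_\pm\vartheta=0$. This proves the
claim. Consequently, each of $\xi_+$ and $\xi_-$ is a finite linear
combination of elements of $\Gamma$.

\medskip\noindent\textbf{Step 3.} \textit{A formula for $\tilde\omega$.}
Let $\mathcal E\subset H$ be the space of invariants of $\pi_1(B)$,
regarded as global flat sections over $B$. It contains $U$ and
$\overline U$. By (a), it is preserved by all loops in the total space,
and the action of a loop on it depends only on the image of the loop in
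$Y$. In particular, $\xi_\pm$ preserve $\mathcal E$. By (H1), the
decomposition of $\mathcal E$ into types is the same at all points of
$B$.

By (b), the classes of the $\eta_i$ are sections over $Y$ of the flat
bundle with fiber $\mathcal E$. Their derivatives in the directions
$w_\pm$ are congruent to $\xi_\pm\eta_i$ modulo $F\cap\mathcal E$.

Fix a point of $B$, and lift $\lambda w_++\lambda^{-1}w_-$ to a tangent
vector of the total space at that point. Let $\dot\omega$ be the
derivative of the class $\omega_q$ in this direction. Then
\[\dot\omega\equiv(\lambda\xi_++\lambda^{-1}\xi_-)\,\omega_q
\pmod{F_q}.\]
By Lemma~\ref{lem:pi}(b),
$\pi_q(\dot\omega)=\lambda a_++\lambda^{-1}a_-=\pi_q(\tilde\omega)$. So
$\dot\omega\equiv\tilde\omega$ modulo $F_q$, by Lemma~\ref{lem:pi}(a).
Both $\tilde\omega$ and $(\lambda\xi_++\lambda^{-1}\xi_-)\omega_q$ lie in
$\overline{F_q}\oplus W_q$. Hence
\begin{equation}\label{eq:formula}
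\tilde\omega=(\lambda\xi_++\lambda^{-1}\xi_-)\,\omega_q
\quad\text{on }B.
\end{equation}

\medskip\noindent\textbf{Step 4.} \textit{Tame representatives.}
Let $\gamma\in\Gamma$. We show that $\gamma\omega_q$ has a $C$-tame
representative at all points of $B$ near $p$, with $C$ depending only on
$\gamma$.

Represent $\gamma$ by a smooth loop $y(s)$ in $Y$. For small $t\neq0$,
lift it to the loop $(y(s),t)$ in the total space. Trivialize the
surfaces $X_{y(s)}$ along the path by diffeomorphisms that follow the
points $z_j(y(s),0)$ and are holomorphic near them. Consider two distinct
points $z_i,z_j$ with the same limit at $t=0$. In a local coordinate, (c)
shows that $z_i-z_j$ is a fixed power of $t$ times a nonvanishing smooth
function of $(s,t)$. Hence, uniformly in $s$ and $t$,
\[|\partial_sz_i-\partial_sz_j|=O(|z_i-z_j|),\qquad
\partial_sz_j=O(|t|).\]
By McShane's extension formula, these velocities extend to a vector field
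supported in fixed coordinate disks, continuous in $s$, and Lipschitz
with a constant independent of $s$ and $t$.

Compose the flow of this field with the trivialization. We obtain
uniformly bi-Lipschitz homeomorphisms $h_t:X\to X$ that fix each
$z_j(y_0,t)$. Their lifts to $\Sigma_q$, taken along the isotopy, induce
the monodromy of the lifted loop. Reversing the loop if necessary, we
have $\gamma\omega_q=[h_t^*\omega_q]$.

Let $m_j$ be the order of $q$ at $z_j$. In each coordinate disk,
$|t^{-m}q|$ is uniformly comparable to $\prod|z-z_j|^{m_j}$, the product
being over the $z_j$ in that disk. Outside the disks it is uniformly
bounded above and below. Since $|h_t(z)-z_j|$ is comparable to $|z-z_j|$,
we get $|h_t^*\omega_q|\leq C|\omega_q|$, as required.

\medskip\noindent\textbf{Step 5.} \textit{Conclusion.}
The maps $\omega_q$ and $\tilde\omega$ are meromorphic at $p$. So if
$\rho$ does not tend to infinity there, it is bounded. Assume that it is
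bounded, and let $t\to0$ through positive values. Put
\[q_t=t^{-m}q,\qquad\omega_t=t^{-m/2}\omega_q,\qquad
\beta_t=\lambda\,t^{-m/2}\tilde\omega.\]
Scaling identifies $\Sigma_{q_t}$ with $\Sigma_q$, and then
$\omega_{q_t}=\omega_t$. By \eqref{eq:formula},
$\beta_t=(\xi_-+\lambda^2\xi_+)\omega_t$. By Steps 2 and 4, these classes
have uniformly tame representatives. They lie in the flat space
$\overline U$, and
$\|\beta_t\|_2=|\lambda|\,\rho\,\|\omega_t\|_2\to0$. So
Lemma~\ref{lem:limit} gives
\[a_-+\lambda^2a_+=\pi_{q_t}(\beta_t)\to0.\]
Thus $a_-=0$, contradicting the assumption that $V$ is not a complex
line.\qed

\subsection*{Proof of Theorem~\ref{thm:planes}}
If $g=0$, Theorems~\ref{thm:structure} and~\ref{thm:flat} show that the
differentials $q_v$, for unit vectors $v\in V$, are all proportional. So
$V$ is a complex line.

Now suppose that $V\subset T_XY_X$ is not a complex line. Since $\lambda$
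is nonconstant, there are points $x_j\in B$ with $\lambda(x_j)\to0$. Then
$\lambda(x_j^*)\to\infty$. By Proposition~\ref{prop:growth}, both
$\rho(x_j)$ and $\rho(x_j^*)$ tend to infinity. This contradicts
$\rho(x_j)\rho(x_j^*)=1$.\qed

\subsection*{Proof of Theorem~\ref{thm:riem}}
The images of the tangent spaces of $M$ are round, so $\dim M=2$ by
Theorem~\ref{thm:slices}. Let $M'\subset M$ be the open set of points $x$
at which $df(T_xM)$ is not a complex line. For each subvariety
$Y\subset\M$ defined over $\Qb$, put
\[M_Y=\{x\in M':Y_{f(x)}=Y\}.\]
If $x\in M_Y$, then $Y$ is smooth at $f(x)$, and $df(T_xM)$ is not
tangent to $Y$ by Theorem~\ref{thm:planes}. So there is a smooth real
function $h$ near $f(x)$ that vanishes on $Y$ and satisfies
$d(h\circ f)_x\neq0$. Near $x$, the set $M_Y$ is therefore contained in a
$C^1$ arc. Hence $M_Y$ has measure zero.

Countably many of the sets $M_Y$ cover the open set $M'$, so $M'$ is
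empty. Locally, the image of $f$ is thus a $C^1$ graph over a complex
line, with complex tangent planes. Such a graph satisfies the
Cauchy--Riemann equations and is a holomorphic curve.\qed

\subsection*{Proof of Corollary~\ref{cor:disk}}
By Theorem~\ref{thm:riem}, each $df_x$ is an isometry onto a complex
line. It is therefore complex linear or anti-linear, and by continuity
the same alternative holds at all points. A holomorphic map
$\mathbb{CH}^1\to\T_{g,n}$ whose differential is isometric at one point
is a Teichm\"uller disk, by the theorem of Earle, Kra and
Krushkal~\cite{EKK}.\qed

\section{Final remarks}\label{sec:final}

\subsection*{Flat curves exist}
The bound in Theorem~\ref{thm:flat} is sharp in positive genus. Let $X$
be the torus $y^3=x(x-1)$, marked at the three points over $x=0,1,\infty$,
and let
\[q_t=(x-t)\,y^{-5}\,dx^2\in Q.\]
The periods of $\omega_{q_t}$ are the integrals of
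$x^{-5/6}(x-1)^{-5/6}(x-t)^{1/2}dx$. They solve a hypergeometric equation
with rational exponents and exponent differences $(2/3,2/3,2/3)$. This is
a tetrahedral case in Schwarz's list, so the monodromy is finite. By
(H1), the pencil becomes a flat family on a finite cover of
$\PP^1\setminus\{0,1,\infty\}$. Families of abelian differentials with
finite monodromy of a similar kind appear in~\cite{DM}. This example shows
why the argument for $g=0$ does not extend, and why \S\ref{sec:rigid} is
needed.

\subsection*{Question}
Is every round real plane in $T_X\T_{g,n}$ a complex line, for every $X$?

\medskip
We have not settled this. A counterexample would have $g\geq1$ and would
not be tangent to $Y_X$. Its dual differentials would lie on a flat
curve, by Theorem~\ref{thm:structure}. A positive answer would follow if
Proposition~\ref{prop:growth} could be proved without the hypothesis
$V\subset T_XY_X$. Theorems~\ref{thm:slices} and~\ref{thm:riem} do not
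depend on the answer.

\end{document}
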